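\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ls}{\lesssim}
\newcommand{\lsf}{\lesssim_F}
\newcommand{\sd}{{\slash\!\!\!\partial}}

\begin{document}

\title[Polynomial bounds and the sharp dispersion threshold]
{Polynomial bounds and the sharp dispersion threshold for wave maps
in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy wave maps from $\R^{2+1}$ to a compact manifold.
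Sterbenz and Tataru bounded their dispersive norm by a double exponential
of the energy, provided that the energy dispersion is doubly exponentially
small. We replace both double exponentials by polynomials. We then show that
a uniform bound holds as soon as the dispersion lies below that of the
solitons of no greater energy. This threshold is sharp, and it has a positive
lower bound which depends only on the target.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the size of large wave maps whose energy is
spread out. We ask how much spreading is needed for a dispersive bound, and
how that bound grows with the energy.

Let $\M\subset\R^N$ be a compact submanifold without boundary, with second
fundamental form $\mathcal S$. A wave map $\phi:I\times\R^2\to\M$ solves
\[
 \Box\phi^a=-\mathcal S^a_{bc}(\phi)\,\partial^\alpha\phi^b\partial_\alpha\phi^c ,
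\]
and conserves the energy $E[\phi]=\int|\nabla_{t,x}\phi|^2dx$. It is
\emph{classical} if $\nabla_{t,x}\phi(t)$ is Schwartz. Finite energy
solutions are defined through the small data theory of Tao \cite{T1} and
Tataru \cite{Tat}, as in \cite[Definition 1.2]{ST1}. Their dispersive size is
measured by the norm $S[I]$ of \cite{ST1}, which contains the Strichartz and
null frame norms. The energy dispersion, and a weaker version which ignores
wavelengths much longer than $I$, are
\[
 ED_I[\phi]=\sup_{k\in\Z}\|P_k\phi\|_{L^\infty[I]},\qquad
 ED^*_I[\phi]=\sup_{k\in\Z}\min\big\{\|P_k\phi\|_{L^\infty[I]},\,2^k|I|\big\}.
\]
The large data theory for general targets rests on the following result.

\begin{thm}[Sterbenz--Tataru {\cite[Theorem 1.3, Remark 1.6]{ST1}}]\label{t:ST}
A wave map of energy $E$ with $ED_I[\phi]\le\epsilon(E)$ obeys
$\|\phi\|_{S[I]}\le F(E)$, and it extends past the finite endpoints of $I$.
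Here $F(E)=\epsilon(E)^{-1}=e^{Ce^{E^M}}$, with $C$ and $M$ large.
\end{thm}

The double exponentials come from an induction on energy, and we know of no
later improvement of either function. Our first theorem makes both polynomial.

\begin{thm}[Polynomial Bounds]\label{t:poly}
There is $C=C(\M)$ such that every finite energy wave map on an interval $I$
with $E[\phi]\le E$ satisfies
\[
 ED^*_I[\phi]\le(2+E)^{-C}\quad\Longrightarrow\quad\|\phi\|_{S[I]}\le(2+E)^{C}.
\]
\end{thm}

The second theorem identifies the best possible $\epsilon(E)$.

\begin{defn}
A \emph{soliton} is a Lorentz transform of a nonconstant finite energy
harmonic map $\R^2\to\M$. With $\inf\emptyset=\infty$, we set
\[
 \epsilon_*(E)=\inf\big\{ED_\R[\Phi]:\ \Phi\text{ a soliton},\ E[\Phi]\le E\big\}.
\]
\end{defn}

\begin{thm}[Sharp Dispersion Threshold]\label{t:sharp}
The following hold.
\begin{enumerate}
\item If $\epsilon<\epsilon_*(E)$, there is $F(E,\epsilon)<\infty$ such that
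every finite energy wave map with $E[\phi]\le E$ and $ED_I[\phi]\le\epsilon$
obeys $\|\phi\|_{S[I]}\le F(E,\epsilon)$.
\item No such bound exists if $\epsilon>\epsilon_*(E)$.
\item There is $\epsilon_0(\M)>0$ with $\epsilon_*(E)>\epsilon_0(\M)$ for all $E$.
\end{enumerate}
\end{thm}

Thus the smallness required in Theorem \ref{t:ST} can be made independent of
the energy. In Theorems \ref{t:poly} and \ref{t:sharp}(1) the solution again
extends past the finite endpoints of $I$. When $\epsilon_*(E)=\infty$, no
dispersion hypothesis is left:

\begin{cor}\label{c:unif}
Suppose that no nonconstant harmonic map $\R^2\to\M$ has energy at most $E$.
Then all wave maps with $E[\phi]\le E$ obey a common bound $\|\phi\|_S\le F(E)$.
\end{cor}

\begin{rem}
For a single solution, the bubbling theorems of Sterbenz and Tataru \cite{ST2}
already give regularity and scattering in the settings of Theorem
\ref{t:sharp}(1) and Corollary \ref{c:unif}. What is new is the uniformity. A
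bound $\|\phi\|_S\le F(E)$ is left open in the introduction of \cite{ST2}.
Uniform bounds were known for hyperbolic targets, by Tao \cite{T4} and
Krieger--Schlag \cite{KS}, and for radial maps into spheres, by
Chiodaroli--Krieger--L\"uhrmann \cite{CKL}.
\end{rem}

\begin{rem}
The function $F(E,\epsilon)$ comes from a compactness argument. It is
therefore not the constructive bound asked for in \cite{ST2}. We obtain an
effective bound only in the range of Theorem \ref{t:poly}, and we do not
optimize the exponent there.
\end{rem}

The proof of Theorem \ref{t:poly} uses no induction on energy. We introduce
a quantity $\D$, a weighted sum of squared $L^2$ norms of null forms, which is
additive over time intervals. We show that $\D\ls(1+E)^2$ for dispersed wave
maps, and that the $S$ norm is $O(1+E)$ on intervals where $\D$ is polynomially
small. It then suffices to count intervals.

Several ideas are borrowed. The function spaces, the paradifferential equation
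and the gauge are those of \cite{ST1}. Bilinear $L^2$ bounds have been derived
from conservation laws by Klainerman--Rodnianski--Tao \cite{KRT},
Planchon--Vega \cite{PV} and Wang--Zhou \cite{WZ}, and in the presence of a
connection by Smith \cite{Sm}. We follow Ifrim--Tataru \cite{IT} in
bootstrapping frequency localized density--flux identities uniformly over
translations. Tao \cite{T3} divided time into polynomially many intervals with
small bilinear $L^2$ norms for free waves, by measuring the low frequency wave
along light rays. The counting of concentration points in Section
\ref{s:bubble} goes back to Bourgain \cite{B}; see \cite{T2} for wave
equations. The last four steps of that section adapt the argument of \cite{ST2}.

\subsection{Plan of the article}
The main line of the argument is in Sections \ref{s:std}--\ref{s:main}.

\textbf{Section \ref{s:std}} lists what we take from \cite{ST1,ST2}.

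\textbf{Section \ref{s:new}} states three new propositions.

\textbf{Section \ref{s:main}} deduces the theorems from them.

\textbf{Sections \ref{s:bil}, \ref{s:control} and \ref{s:bubble}} prove the
three propositions in turn.

\section{Notation, Function Spaces, and Known Estimates}\label{s:std}

\subsection{Constants and multipliers}
All constants may depend on $\M$. For $F\ge2$, the notation $X\lsf Y$ means
$X\le F^CY$. The constants $\delta_0\ll\delta\ll1$ are those of \cite{ST1}.
The constant $\sigma>0$ may decrease from line to line.

We write $\nabla=\nabla_{t,x}$ and $f^y=f(\cdot-y)$. The null form
$\Q(f,g)=\partial^\alpha f\,\partial_\alpha g$ is taken for all pairs of
components. The multipliers $P_k$, $T_k$, $Q_k$ localize $|\xi|$, $|\tau|$ and
the modulation $||\tau|-|\xi||$, respectively, to size $2^k$, and $Q^\pm$ adds
the restriction $\pm\tau>0$. On such a half-wave, $P_\kappa$ localizes the
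velocity $\mp\xi/|\xi|$ to an arc $\kappa$. A subscript on a function denotes
its spatial frequency. Integrals over a frequency index refer to the
continuous Littlewood--Paley decomposition. The norm $X_p^{0,b}$ is the
$\ell^p_l$ norm of $2^{bl}\|Q_lf\|_{L^2}$.

\subsection{The spaces $S$, $DS$ and $N$}
These translation invariant spaces are defined in \cite[Section 5]{ST1}. One
has $\|f\|_S^2=\|f\|_{L^\infty}^2+\sum_k\|f_k\|_S^2$ and
$\|f_k\|_S\approx\|\nabla f_k\|_{DS}$. At unit frequency,
\[
 \|g\|_{DS}\approx\|g\|_{Str}+\sup_h|g|_h,\qquad
 |g|_h=2^{h/2}\|Q_hg\|_{L^2}+\|g\|_{S[0;h]} .
\]
Here $Str$ is an intersection of spaces $L^q_tL^r_x$ which includes
$L^\infty L^2$. The term $S[0;h]$ is a null frame norm of $Q_{<h}g$, present
only for $h<-20$. The next statement is contained in
\cite[Propositions 2.3, 3.10, 5.4]{ST1}, and is largely due to \cite{T1,Tat}.

\begin{prop}\label{p:std}
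The following bounds hold.
\begin{itemize}
\item (Linear estimates) Multiplication by $\chi_I$ is bounded on $N$ and on
$DS$. At fixed frequency, $L^1L^2+X_1^{0,-1/2}\subset N\subset X_\infty^{0,-1/2}$.
Moreover,
\begin{gather}
 \|f_k\|_{S[I]}\approx\|\chi_I\nabla f_k\|_{DS}
   \ls\|\nabla f_k(t_0)\|_{L^2}+\|\Box f_k\|_{N[I]},\label{lin}\\
 |\langle H_k,g\rangle|\ls\|H_k\|_N\|g\|_{DS},\label{dual}\\
 \|f\|_{S[\bigcup I_i]}\ls\textstyle\sum_i\|f\|_{S[I_i]}
   \quad\text{for consecutive intervals } I_i.\label{tri}
\end{gather}
For a classical wave map, $\|\phi\|_{S[J]}$ is continuous in the endpoints of
$J$, with a limit $O(1+E[\phi]^{1/2})$ as $J$ shrinks to a point.

\item (Products) $S$ is an algebra, and
\begin{gather}
 \|f_{<k+O(1)}g_k\|_S\ls\|f\|_S\|g_k\|_S,\qquad
 \|P_k(f_{<k+O(1)}H_k)\|_N\ls\|f\|_S\|H_k\|_N,\label{lh}\\
 \|P_k(f_ig_j)\|_S\ls2^{-\delta(\max\{i,j\}-k)}\|f_i\|_S\|g_j\|_S,\label{hh}\\
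 \|P_k(f_iH_j)\|_N\ls2^{-\delta(k-j)_+}\|f_i\|_S\|H_j\|_N,\label{SN}\\
 \|\nabla f_j\,g_k\|_{DS}\ls2^{j-k}\|f_j\|_S\|g_k\|_S\qquad(j<k-10).\label{DS}
\end{gather}
Composition with a bounded smooth function with bounded derivatives preserves
$S$ bounds and frequency envelopes, up to a polynomial factor in the $S$ norm.

\item (Null forms) For all $j,k$,
\begin{equation}\label{L2}
 \|\Q(f_j,g_k)\|_{L^2}\ls2^{\min\{j,k\}/2}\|f_j\|_S\|g_k\|_S .
\end{equation}
For $i,j\le k-10$ and factors of unit $S$ norm,
\begin{equation}\label{null}
 \|\Q(f_j,g_k)\|_N\ls1,\qquad\|f'_i\,\Q(f_j,g_k)\|_N\ls2^{-\delta(i-j)_+}.
\end{equation}

\item (Fine products) For $l\le j\le k-10$,
\begin{gather}
 2^{l/2}\|\nabla Q_l(f_jg_k)\|_{L^2}\ls2^{\delta(l-j)}\|f_j\|_S\|g_k\|_S,\label{fineS}\\
 \|f_j\,Q_lH_k\|_N\ls2^{\delta(l-j)}\|f_j\|_S\|H_k\|_N.\label{fineN}
\end{gather}
For $l>10$, arcs $\kappa,\kappa'$ of length $2^{-l}$ at distance at least
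$2^{2-l}$, and any signs,
\begin{equation}\label{PW}
 \|P_\kappa Q^\pm_{<j-2l}f_j\cdot P_{\kappa'}Q^\pm_{<k-2l}g_k\|_{L^2}
 \ls2^{l/2-j/2-k}\|f_j\|_S\|g_k\|_S .
\end{equation}
If $g\in L^2$ has unit frequency and $a$ has space-time frequency
$\ls2^{h-20}$, then
\begin{equation}\label{semi}
 |g|_h\ls\sum_{l\le h+O(1)}2^{l/2}\|Q_lg\|_{L^2},\qquad
 |P_{O(1)}(ag)|_h\ls\|a\|_{L^\infty}\|g\|_{DS}.
\end{equation}
\end{itemize}
\end{prop}

The definitions and Bernstein's inequality also give
$\|Q_{<O(1)}g_0\|_S\ls\|g_0\|_{DS}$ and, for $l\ge j+10$,
\begin{equation}\label{time}
 2^l\|T_{\ge l}f_j\|_{L^2L^\infty}+\|\nabla T_{\ge l}f_j\|_{L^2L^\infty}
 \ls2^{j-l/2}\|f_j\|_S .
\end{equation}

\subsection{The paradifferential equation and its gauge}
Our standing hypothesis is that $\phi$ is a classical wave map on a compact
interval $I\ni t_0$, and that
\begin{equation}\label{H}
 E[\phi]\le E,\qquad\|\phi\|_{S[I]}\le F,\qquad ED_I^*[\phi]\le\epsilon:=F^{-C_1}.
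\end{equation}
Here $F\ge2$, and the large constant $C_1$ is chosen last. Neither $\sigma$
nor the exponents in $\lsf$ depend on $C_1$. Put
\[
 c_k=\sup_j2^{-\delta_0|j-k|}\|\phi_j\|_{S[I]},\qquad
 b_k=\|\nabla\phi_k(t_0)\|_{L^2}+F^{-1}c_k .
\]
Then $\sum c_k^2\ls F^2$ and $b_k\ls c_k$, while
\begin{equation}\label{bsum}
 \textstyle\sum_kb_k^2\ls1+E .
\end{equation}
Any quantity which is $\lsf\epsilon^\sigma c_k$ is at most $b_k$.

Let $\A^a_{bc}=\mathcal S^a_{bc}-\mathcal S^b_{ac}$, extended smoothly to
$\R^N$ with compact support. Define $m$ by $2^{-m}\approx\epsilon^{\sigma_0}$,
with $\sigma_0>0$ small and fixed. For a given $k$ we use the real
antisymmetric matrices $A^\alpha=\A(\phi)_{<k-m}\partial^\alpha\phi_{<k-m}$.

\begin{prop}\label{p:para}
Under \eqref{H} we have, on $I$,
\begin{gather}
 \Box\phi_k+2A^\alpha\partial_\alpha\phi_k=G_k,\qquad
 \|G_k\|_{N[I]}\lsf\epsilon^\sigma c_k,\label{para}\\
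 \|A\|_{L^\infty}\lsf2^{k-m},\qquad
 \|(\partial_\alpha A^\alpha)g_k\|_{N[I]}\lsf2^{-\delta m}\|g_k\|_S,\label{A}\\
 \|\nabla\phi_k\|_{L^\infty L^2[I]}\ls b_k.\label{en}
\end{gather}
\end{prop}

\begin{proof}
With $ED$ in place of $ED^*$, \eqref{para} is proved in
\cite[Sections 10.1, 10.3]{ST1}. The dispersion enters there, through
\cite[Proposition 3.6]{ST1}, only in the bilinear bounds of
\cite[Proposition 3.4]{ST1}. For normalized inputs with
$\|f_i\|_{L^\infty}\le\eta$, these read
\[
 \|\Q(f_i,g_j)\|_{L^2[I]}\ls\eta^\delta2^{\max\{i,j\}/2},\qquad
 \|\Q(f_i,g_j)\|_{N[I]}\ls\eta^\delta2^{C|i-j|}.
\]
If instead $2^i|I|\le\eta$, both follow from
$\|\Q(f_i,g_j)\|_{L^\infty L^2}\ls2^i$ and H\"older's inequality in time.
Hence $ED^*$ suffices.

The bounds \eqref{A} are contained in \cite[Lemma 9.1]{ST1}. For \eqref{en},
let $D=\partial+A$ and let $\mathcal F$ be its curvature. The time derivative
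of $\|D\phi_k\|_{L^2_x}^2$ is a linear combination of
$\langle D^\alpha D_\alpha\phi_k,D_0\phi_k\rangle$ and
$\langle\mathcal F_{0\alpha}D^\alpha\phi_k,\phi_k\rangle$. By Step 1 of
\cite[Section 9]{ST1},
\[
 \|D^\alpha D_\alpha\phi_k-G_k\|_{N[I]}
 +2^{-k}\|\mathcal F_{0\alpha}D^\alpha\phi_k\|_{N[I]}
 +\|A\phi_k\|_{DS[I]}\lsf2^{-\delta m}c_k .
\]
By \eqref{dual}, $\|D\phi_k\|_{L^2_x}^2$ therefore varies by
$\lsf\epsilon^\sigma c_k^2$ over $I$. This gives \eqref{en}.
\end{proof}

The next statement is taken from \cite[Proposition 3.1, Lemma 8.1]{ST1} and
Step 2 of \cite[Section 9]{ST1}.

\begin{prop}\label{p:gauge}
Assume \eqref{H}. Let $B_s=\A(\phi)_{<s-10}\phi_s$, and let the orthogonal
matrices $U_{<s}$ solve $\partial_sU_{<s}=U_{<s}B_s$, $U_{<-\infty}=\mathrm{Id}$.
With all norms taken on $I$,
\begin{equation}\label{U}
\begin{gathered}
 \|B_s\|_S\lsf c_s,\qquad\|P_j\partial_sU_{<s}\|_S\lsf2^{-\delta|j-s|}c_s,\\
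 \|P_jU_{<s}\|_S\lsf2^{-5(j-s)_+}c_j .
\end{gathered}
\end{equation}
For $U=U_{<k-m}$ we have
\begin{equation}\label{boxU}
 \|\Box U\cdot g_k\|_N\lsf\epsilon^\sigma\|g_k\|_S,
\end{equation}
and $v=P_{[k-5,k+5]}(U\phi_k)$ obeys
\begin{equation}\label{boxv}
 \|\Box v\|_N\lsf\epsilon^\sigma c_k+\iint_{s<k-m,\ j<k-10}R(s,j)\,ds\,dj,
\end{equation}
where
\begin{multline*}
 R(s,j)=1_{j\ge s-10}\|\A(\phi)_j\,\Q(\phi_s,\phi_k)\|_N
 +1_{j<s-10}\|\phi_s\,\Q(\A(\phi)_j,\phi_k)\|_N\\
 +\|B_s\,\Q(P_jU_{<s},\phi_k)\|_N .
\end{multline*}
\end{prop}

To read off \eqref{boxv}, note that
$\Box(U\phi_k)=\Box U\phi_k+UG_k-2U(A^\alpha-U^\dagger\partial^\alpha U)\partial_\alpha\phi_k$,
and that $A^\alpha-U^\dagger\partial^\alpha U$ equals
\[
 \int_{-\infty}^{k-m}\Big(\A(\phi)_{[s-10,k-m]}\partial^\alpha\phi_s
 -\partial^\alpha\A(\phi)_{<s-10}\phi_s
 +[B_s,U_{<s}^\dagger\partial^\alpha U_{<s}]\Big)ds .
\]
Step 2A of \cite[Section 9]{ST1} removes the outer factor $U$ and the
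frequencies of $U_{<s}$ above $2^{k-10}$. The remaining undifferentiated gauge
factor is discarded by \eqref{lh}.

\begin{rem}
We take the results of \cite{ST1} as published, with one caution. The proofs
there pass through an auxiliary norm $\underline X$ and a
$High\times High\Rightarrow Low$ refinement of \eqref{L2}. Two colliding wave
packets show that the extra gain in that refinement is lost when the output
modulation is comparable to the input frequency. So $\underline X$ needs a
weaker weight at modulations far above the frequency. The norms $S$ and $N$
already carry such a weight, and we have quoted neither the refinement nor any
$\underline X$ bound.
\end{rem}

\subsection{Compactness and rigidity}

\begin{prop}[{\cite[Proposition 5.1, Theorem 4.1]{ST2}}; see also
{\cite[Lemma 2.3]{G}}]\label{p:comp}
There is $E_0>0$ for which the following hold.
\begin{enumerate}
\item Let $\phi_n$ be smooth wave maps on a space-time cube $3K$, with energy
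at most $E_0$ on its time slices. Suppose that $X\phi_n\to0$ in $L^2(3K)$ for
a smooth time-like field $X$. Then a subsequence converges in $H^1(K)$ to a
wave map $\Phi$ with $X\Phi=0$.
\item A smooth finite energy wave map in $\{|x|<t\}$ which depends only on
$x/t$ is constant.
\end{enumerate}
\end{prop}

\section{The New Estimates}\label{s:new}

The first proposition replaces the $S$ norms in \eqref{L2} by energies. Its
implicit constant does not depend on $F$.

\begin{prop}[A Priori Null Form Bound]\label{p:bil}
Under \eqref{H}, for all $j,k\in\Z$ and $y\in\R^2$,
\[
 \|\Q(\phi_j^y,\phi_k)\|_{L^2[I]}\ls2^{\min\{j,k\}/2}\,b_jb_k .
\]
\end{prop}

Let $\mu_j(y)=2^{2j}(1+2^j|y|)^{-3}$ on $\R^2$. For given $k\in\Z$ and $I$,
define the seminorms
\begin{equation}\label{bracket}
 [f]_j^2=2^{-j}\int\|\Q(f^y,\phi_k)\|^2_{L^2[I]}\,\mu_j(y)\,dy,\qquad j\in\R,
\end{equation}
and set
\[
 d_k^2=\int_\R[\phi_j]_j^2\,dj,\qquad\D(I)=\sum_kd_k^2 .
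\]
Thus $\D(I)$ is the integral over $I$ of a nonnegative function of time. A
continuous Littlewood--Paley piece is an average of translates of $O(1)$
discrete ones. Hence Proposition \ref{p:bil} and \eqref{bsum} give
\begin{equation}\label{Dbound}
 \D(I)\ls(1+E)^2\qquad\text{under \eqref{H}}.
\end{equation}
The second proposition says that $\D$ controls the $S$ norm.

\begin{prop}[Control by Null Forms]\label{p:control}
If \eqref{H} holds and $\D(I)\le\epsilon^2$, then
\[
 \|\phi\|_{S[I]}\ls(1+E)^{1/2}(\log F)^2 .
\]
\end{prop}

The third is a bubbling theorem for sequences of solutions. Its proof uses
Theorem \ref{t:poly}.

\begin{prop}[Bubbling for Sequences]\label{p:bubble}
Let $\phi_n$ be classical wave maps on compact intervals $I_n$, with bounded
energy and $\|\phi_n\|_{S[I_n]}\to\infty$. Then, after translations, dilations
and possibly time reversal, a subsequence converges to a soliton in
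$H^1_{loc}((-c,c)\times\R^2)$ for some $c>0$.
\end{prop}

\section{Proofs of the Main Results}\label{s:main}

A finite energy wave map on a compact interval is an $S$ limit of classical
ones, with convergence of the energy dispersion \cite[Section 4]{ST1}. The $S$
norm on a general interval is the supremum over its compact subintervals. We
may therefore work with classical maps on compact intervals.

\begin{proof}[Proof of Theorem \ref{t:poly}]
\step{1}{Intervals with small $\D$}
Let $F_0=C_0(1+E)$ with $C_0$ large. We claim that
\begin{equation}\label{short}
 ED^*_J[\phi]\le F_0^{-C_1},\quad\D(J)\le F_0^{-2C_1}
 \quad\Longrightarrow\quad\|\phi\|_{S[J]}\le F_0 .
\end{equation}
The hypotheses pass to subintervals, and the conclusion holds on very short
ones. On a subinterval where it holds, Proposition \ref{p:control} improves it
to $C(1+E)^{1/2}(\log F_0)^2\le F_0/2$. Continuity of the $S$ norm gives
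\eqref{short}.

\step{2}{Counting the intervals}
Let $F_1=C_2(1+E)^2F_0^{2C_1+1}$ with $C_2$ large, and assume
$ED_I^*[\phi]\le F_1^{-C_1}$. Let $I'\subset I$ be an interval with
$\|\phi\|_{S[I']}\le F_1$. By \eqref{Dbound}, it splits into
$O((1+E)^2F_0^{2C_1})$ intervals to which \eqref{short} applies. By \eqref{tri},
\[
 \|\phi\|_{S[I']}\le C(1+E)^2F_0^{2C_1+1}\le F_1/2 .
\]
By continuity, $\|\phi\|_{S[I]}\le F_1$. Since $F_1$ is polynomial in $E$, the
theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
\step{1}{The uniform bound}
If (1) fails, there are classical $\phi_n$ with $E[\phi_n]\le E+o(1)$,
$ED_{I_n}[\phi_n]\le\epsilon+o(1)$ and $\|\phi_n\|_{S[I_n]}\to\infty$.
Proposition \ref{p:bubble} yields a soliton $\Phi$ with $E[\Phi]\le E$. Along
a subsequence the dilation factors converge modulo powers of $2$. After
dilating $\Phi$, we may thus take them to be powers of $2$, which preserve
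$ED$. The maps are uniformly bounded and converge locally, so their
projections $P_k$ converge as distributions. Hence
$ED_\R[\Phi]\le\epsilon<\epsilon_*(E)$, a contradiction.

\step{2}{Sharpness}
For a soliton, $\|\nabla P_k\Phi(t)\|_{L^\infty}$ does not depend on $t$ and
is nonzero for some $k$. So the $L^4L^\infty$ component of its $S[\R]$ norm
is infinite. This proves (2).

\step{3}{The lower bound on $\epsilon_*$}
In rotated coordinates, a soliton at time zero is $f(x)=q(\Gamma x_1,x_2)$,
with $\Gamma\ge1$ and $q$ harmonic of finite energy. By \cite{SU}, $q$ extends
smoothly to the sphere and is weakly conformal. Let
$\Lambda=\|\nabla_xq\|_{L^\infty}\in(0,\infty)$. Elliptic estimates on balls
of radius $\Lambda^{-1}$ give $\|\nabla_x^2q\|_{L^\infty}\ls\Lambda^2$, and
conformality gives $\|\partial_1q\|_{L^\infty}=\Lambda/\sqrt2$. With
$\eta=ED_\R[\Phi]$ we obtain
\[
 \Gamma\Lambda\ls\|\nabla_xf\|_{L^\infty}
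 \ls\sum_k\min\{2^k\eta,\ 2^{-k}\Gamma^2\Lambda^2\}\ls\eta^{1/2}\,\Gamma\Lambda .
\]
So $\eta\gtrsim1$, with a constant which depends only on $\M$.
\end{proof}

Lorentz transformations do not decrease the energy of a harmonic map, and
$ED\ls1$ for all maps into $\M$. This gives Corollary \ref{c:unif}. As for the
extension past a finite endpoint, a finite $S$ norm implies
$\sum_k\|\nabla\phi_k\|^2_{L^\infty L^2}<\infty$. The energy on small balls is
then small, uniformly in time. The small data theory and finite speed of
propagation continue the solution.

\section{The A Priori Bound for Null Forms}\label{s:bil}

Here we prove Proposition \ref{p:bil}. Let $\psi_k$ be the extension of
$\phi_k$ by free waves outside $I$, and extend $A$ and $G_k$ by zero. Then
\eqref{para} holds for $\psi_k$ on $\R^{2+1}$, and
\[
 \|\psi_k\|_S\ls c_k,\qquad\|\nabla\psi_k\|_{L^\infty L^2}\ls b_k .
\]
Fix a small absolute constant $\lambda>0$. Let $F^{-4}\le\theta\le1$ and
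$\omega\in\mathbb S^1$. A \emph{$(k,\theta,\omega)$-multiplier} is a
space-time multiplier $\Pi$ whose symbol is supported in
\[
 |\tau-\tau_0|\le\lambda2^k,\qquad|\xi+\tau\omega|\le\lambda\theta2^k
\]
for some $|\tau_0|\approx2^k$, and whose kernel obeys
$\int|K(y)|(1+\theta2^k|y|)\,dy\ls1$.

\subsection{Almost conservation of charge}
For the complex valued function $u=\Pi\psi_k$, consider the current
$\mathcal J^\alpha=\operatorname{Im}\langle\partial^\alpha u+A^\alpha u,u\rangle$.
Since $A$ is real and antisymmetric, away from the endpoints of $I$ we have
\begin{equation}\label{charge}
 \partial_\alpha\mathcal J^\alpha=\operatorname{Im}\langle H,u\rangle,\qquad
 H=\Box u+2A^\alpha\partial_\alpha u+\chi_I(\partial_\alpha A^\alpha)u .
\end{equation}

\begin{lem}\label{l:H}
We have $\|H\|_N\lsf\epsilon^\sigma c_k$.
\end{lem}

\begin{proof}
Rescale to $k=0$ and write $\psi=\psi_0$. Then
\[
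 H=\Pi G_0+\chi_I(\partial_\alpha A^\alpha)u
 +2\int K(y)\,(A-A^y)^\alpha\partial_\alpha\psi^y\,dy .
\]
The first two terms are covered by \eqref{para} and \eqref{A}. As
$\theta^{-1}\le F^4$, it suffices to show, for $y=(y_0,y')\in\R^{2+1}$, that
\[
 \|(A-A^y)^\alpha\partial_\alpha\psi^y\|_N\lsf\epsilon^\sigma(1+|y|)c_0 .
\]
The times which lie in exactly one of $I$ and $I+y_0$ have measure at most
$2|y|$. By \eqref{A}, they contribute $\lsf2^{-m}|y|c_0$ in $L^1L^2$. On
$I\cap(I+y_0)$ the expression equals
\[
 \sum_{j<-m}\Big(\big(\A(\phi)_j-\A(\phi)_j^y\big)\Q(\phi_{<-m},\psi^y)
 +\A(\phi)^y_{<-m}\,\Q(\phi_j-\phi_j^y,\psi^y)\Big).
\]
We extend $\phi$ and $\A(\phi)$ in $S$. Let $f_j$ be either of the two
differences, and split it at time frequency $2^{j/2}$.

For the low part, $\|T_{<j/2}f_j\|_S\lsf2^{j/2}|y|$. By \eqref{lh} and
\eqref{null}, it contributes $\lsf|j|2^{j/2}|y|c_0$.

The high part of the undifferentiated difference contributes $\lsf2^{j/4}c_0$
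in $L^1L^2$, by \eqref{time} and \eqref{L2}.

There remain the terms $\Q(T_lf_j,\psi^y)$ with $l\ge j/2$. By \eqref{time},
the part $Q_{\ge l-10}\psi^y$ contributes $\lsf2^{j-l}c_0$ in $L^1L^2$.
Consider $Q_{<l-10}\psi^y$. If $|l|>20$, the product has modulation
$\approx2^l$, and it obeys the same bound in $X_1^{0,-1/2}$. If $|l|\le20$,
then $\|\nabla T_lf_j\|_{X_1^{0,-1/2}}\lsf1$ and
$\|\nabla Q_{<l-10}\psi^y\|_S\ls c_0$, so \eqref{SN} gives
$\lsf2^{\delta j}c_0$. Summing over $l\ge j/2$ and $j<-m$ completes the proof.
\end{proof}

We now test \eqref{charge} against rough weights. To do so we need a $DS$
bound for the weighted wave, and this will be supplied by the very quantity
we are estimating.

\begin{lem}\label{l:weight}
Let $u=\Pi\psi_k$ as above, and let $L_\omega=\partial_t+\omega\cdot\nabla_x$.
If $a$ is real, bounded and Lipschitz, with $L_\omega a\ge\theta|\nabla_xa|$,
then
\[
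 \iint L_\omega a\,|u|^2\,dx\,dt\ls2^{-2k}b_k^2\,\|a\|_{L^\infty}.
\]
\end{lem}

\begin{proof}
Take $k=0$ and $\|a\|_{L^\infty}=1$. Note that
$|\nabla a|\ls\theta^{-1}L_\omega a$. Fix $R>0$ and let
\[
 Y^2=\sup_{z\in\R^{2+1}}\ \sup_{|J|=R}\iint_{J\times\R^2}L_\omega a^z\,|u|^2<\infty .
\]
The supremum is unchanged if $u$ is translated. We shall prove $Y\ls b_0$
uniformly in $R$. Fix $z$ and the interval $J$, and write $a$ for $a^z$.

\step{1}{The main term}
By the Fourier support of $u$,
\[
 \partial_tu=i\tau_0u+\lambda\,\nu_1*u,\qquad
 (\nabla_x+\omega\partial_t)u=\lambda\theta\,\nu_2*u,
\]
where the measures $\nu_1,\nu_2$ have mass bounded independently of
$\lambda$ and $\theta$. In the signature $(-,+,+)$,
\[
 -\mathcal J^\alpha\partial_\alpha a
 =\operatorname{Im}\langle\partial_tu,u\rangle L_\omega a
 -\operatorname{Im}\langle(\nabla_x+\omega\partial_t)u,u\rangle\cdot\nabla_xa
 +O(|A||\nabla a||u|^2).
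\]
By Cauchy--Schwarz, the integral of this over $J\times\R^2$ is
\[
 \tau_0\iint_{J\times\R^2}L_\omega a\,|u|^2
 +O\big(\lambda+\theta^{-1}\|A\|_{L^\infty}\big)Y^2 .
\]
On the other hand, we may cut $J$ at the endpoints of $I$ and integrate by
parts using \eqref{charge}. The boundary terms are $O(b_0^2)$. The source
term is at most $|\langle H,a\chi_Ju\rangle|$.

\step{2}{The source term}
Let $g=\chi_Ju$, so that $\|g\|_{DS}\ls c_0$. Let $a_h$ be the mollification
of $a$ at space-time frequency $2^{h-20}$. Then $|a-a_h|\ls1$, and $|a-a_h|$
is also bounded by $C2^{-h}$ times an average of translates of $|\nabla a|$.
Therefore
\[
 \|(a-a_h)g\|_{L^2}^2\ls2^{-h}\theta^{-1}Y^2 .
\]
Apply the first bound in \eqref{semi} to $(a-a_h)g$ and the second to $a_hg$.
The Strichartz norms of $ag$ are bounded by those of $g$. We obtain
$\|P_{O(1)}(ag)\|_{DS}\ls c_0+\theta^{-1/2}Y$.

Now use \eqref{dual}, take the supremum over $z$ and $J$, and absorb the error
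from Step 1. This gives
\[
 Y^2\ls b_0^2+\|H\|_N\big(c_0+\theta^{-1/2}Y\big),
\]
and Lemma \ref{l:H} yields $Y\ls b_0$.
\end{proof}

\subsection{Transverse interactions}

\begin{lem}\label{l:trans}
Let $\Pi$ be a $(j,\theta,\omega)$-multiplier and $\Pi'$ a
$(k,\theta,\omega')$-multiplier, with $|\omega-\omega'|\ge2\theta$. Then any
translates $u$ of $\Pi\psi_j$ and $u'$ of $\Pi'\psi_k$ obey
\[
 \big\||u||u'|\big\|_{L^2}\ls\theta^{-1/2}2^{-j/2-k}b_jb_k .
\]
\end{lem}

\begin{proof}
Call a Lipschitz curve $\gamma:\R\to\R^2$ admissible if
$|\dot\gamma-\omega'|\le\theta$. Let $e=(\omega-\omega')/|\omega-\omega'|$. If
$\zeta$ is bounded, Lipschitz and nondecreasing, the weight
$a=\zeta(e\cdot(x-\gamma(t)))$ satisfies
\[
 L_\omega a=\zeta'\,e\cdot(\omega-\dot\gamma)\ge\theta\zeta'=\theta|\nabla_xa| .
\]
Apply Lemma \ref{l:weight} to $u$ and let $\zeta$ tend to the Heaviside
function. Bernstein's inequality on the line $e\cdot(x-\gamma(t))=0$ then gives
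\begin{equation}\label{curve}
 \int|u(t,\gamma(t))|^2dt\ls2^j\int\!\!\int_{e\cdot(x-\gamma(t))=0}|u|^2
 \ls\theta^{-1}2^{-j}b_j^2 .
\end{equation}

Next we build a weight for $u'$ out of $u$. Let $0\le f\le|u|^2$ be Lipschitz
and compactly supported, and put
\[
 a(t,x)=\sup\Big\{\int_{-\infty}^tf(s,\gamma(s))\,ds:\
 \gamma\text{ admissible},\ \gamma(t)=x\Big\}.
\]
Translating the curves shows that $a$ is Lipschitz. By \eqref{curve},
$\|a\|_{L^\infty}\ls\theta^{-1}2^{-j}b_j^2$. Prolonging a curve by a straight
segment shows that $\partial_ta+p\cdot\nabla_xa\ge f$ whenever
$|p-\omega'|\le\theta$, at every point where $a$ is differentiable. Minimizing
over $p$ gives
\[
 L_{\omega'}a\ge f+\theta|\nabla_xa| .
\]
Lemma \ref{l:weight} for $u'$ yields
$\iint f|u'|^2\ls\theta^{-1}2^{-j-2k}b_j^2b_k^2$. Let $f$ increase to $|u|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bil}]
By symmetry, let $j\le k$. All bounds below hold for arbitrary translates of
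the two factors, so we omit $y$.

\step{1}{Reduction to half-waves}
By \eqref{L2}, $\|A^\alpha\partial_\alpha\psi_k\|_{L^2}\lsf2^{(k-m)/2}c_k$.
Together with \eqref{para} and $N\subset X_\infty^{0,-1/2}$, this gives
\[
 \|Q_{<h}\Box\psi_k\|_{L^2}\lsf\epsilon^\sigma(2^{h/2}+2^{k/2})c_k .
\]
Put $\psi_k^\pm=Q^\pm_{<k-10}\psi_k$. Dividing by the symbol of $\Box$, we get
for $l\ge0$
\begin{equation}\label{mod}
 2^{-l}\|\nabla Q_{\ge k-l}\psi_k\|_{L^2}
 +\|(\partial_t\mp i|D_x|)\psi_k^\pm\|_{L^2}\lsf\epsilon^\sigma2^{-k/2}c_k .
\end{equation}
We may thus replace $\nabla\psi_k$ by
$\sum_\pm(\pm i|D_x|,\nabla_x)\psi_k^\pm$, and likewise $\nabla\psi_j$.
Indeed, in each error term we use \eqref{mod} for one factor and the energy
bound for the other, with Bernstein's inequality at frequency $2^j$. The error
is $\lsf\epsilon^\sigma2^{j/2}c_jc_k$, hence at most $2^{j/2}b_jb_k$.

\step{2}{Angular decomposition}
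For each pair of signs, the remaining form has symbol
$\pm\frac12|\xi||\xi'||\omega-\omega'|^2$, where $\omega,\omega'$ are the two
velocities. Take a smooth Whitney decomposition of $\{\omega\ne\omega'\}$. For
each dyadic $\theta\le1$ it has $O(\theta^{-1})$ pairs of arcs
$\kappa,\kappa'$, of length $2^{-l}\approx\lambda^2\theta$ and at distance
between $2\theta$ and $20\theta$. Each piece of the symbol is $2^{j+k}\theta^2$
times the Fourier transform of a kernel of bounded mass. We claim that
\begin{equation}\label{caps}
 \|P_\kappa\psi_j^\pm\cdot P_{\kappa'}\psi_k^\pm\|_{L^2}
 \ls\theta^{-1/2}2^{-j/2-k}
 \begin{cases}b_jb_k,&\theta\ge F^{-4},\\ c_jc_k,&\theta<F^{-4}.\end{cases}
\end{equation}
Since $\theta^{-1}\cdot\theta^2\cdot\theta^{-1/2}=\theta^{1/2}$, summation
then gives the required bound
\[
 2^{j/2}\big(b_jb_k+F^{-2}c_jc_k\big)\ls2^{j/2}b_jb_k .
\]

\step{3}{Proof of \eqref{caps}}
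Let $\theta\ge F^{-4}$. By \eqref{mod} we may discard, as in Step 1, the
modulations above $2^{j-l}$ in the first factor and above $2^{k-l}$ in the
second. What remains is a sum of $O(1)$ products of the kind in Lemma
\ref{l:trans}.

Let $\theta<F^{-4}$. If the two modulations are below $2^{j-2l}$ and
$2^{k-2l}$, use \eqref{PW}. For the other terms, Bernstein's inequality on a
sector gives
\begin{align*}
 \|Q_{\ge j-2l}P_\kappa\psi_j^\pm\|_{L^2L^\infty}
 \|P_{\kappa'}\psi_k^\pm\|_{L^\infty L^2}
 &\ls\theta^{-1/2}2^{-j/2}c_j\cdot2^{-k}c_k,\\
 \|Q_{<j-2l}P_\kappa\psi_j^\pm\|_{L^\infty}
 \|Q_{\ge k-2l}P_{\kappa'}\psi_k^\pm\|_{L^2}
 &\ls\theta^{1/2}c_j\cdot\theta^{-1}2^{-3k/2}c_k .
\end{align*}
Both suffice, since $j\le k$.
\end{proof}

\section{From Null Forms to the $S$ Norm}\label{s:control}

Here we prove Proposition \ref{p:control}. All norms are taken on $I$ unless a
cutoff $\chi_I$ is shown. The indices $k$ with $d_k>\epsilon c_k$ contribute
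at most $\epsilon^{-2}\D(I)\le1$ to $\|\phi\|_S^2$. By \eqref{bsum}, it is
enough to show that
\begin{equation}\label{goal}
 d_k\le\epsilon c_k\quad\Longrightarrow\quad\|\phi_k\|_S\ls(\log F)^2\,b_k .
\end{equation}
Fix such a $k$, rescale to $k=0$, and write $\psi=\phi_0$. We call a function
$\alpha_j$ of $j\in\R$ \emph{small} if
$\|\alpha\|_{L^2(dj)}\lsf\epsilon^\sigma c_0$. By assumption, $[\phi_j]_j$ is
small.

\subsection{Transfer of smallness to the gauge}

\begin{lem}\label{l:small}
The functions $[\A(\phi)_j]_j$, $[B_j]_j$ and $\sup_s[P_jU_{<s}]_j$ are small.
\end{lem}

\begin{proof}
The kernel of $P_j$ is $O(\mu_j)$, and $\mu_j*\mu_j\ls\mu_j$. From this,
\eqref{bracket} and \eqref{L2} we get
\begin{equation}\label{rules}
\begin{gathered}
 [P_jf]_j\ls[f]_j,\qquad\|\Q(f_j,\psi)\|_{L^2}\ls2^{j/2}[f_j]_j,\\
 [f]_j\ls2^{2|i-j|}[f]_i,\qquad[f_i]_j\ls2^{(i-j)/2}\|f_i\|_S\,c_0 .
\end{gathered}
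\end{equation}
We use the following principle. Let $f_i$ be a family with
$\|f_i\|_S\lsf c_i$ and $[f_i]_i$ small. If for every $n\ge10$
\begin{equation}\label{principle}
 \alpha_j\lsf\int_{-\infty}^{j+n}[f_i]_j\,di+2^{-\delta n/2}c_jc_0,
\end{equation}
then $\alpha$ is small. Indeed, by \eqref{rules} the integral is
$\lsf2^{2n}\int_{|i-j|\le n}[f_i]_i\,di+2^{-n/4}c_jc_0$, and we may take
$2^{-n}$ to be a small power of $\epsilon$.

Write $\A(\phi)=\A(\phi_{<j+n})+\A'\cdot\phi_{\ge j+n}$, where $\A'$ is a
smooth function of $\phi_{<j+n}$ and $\phi_{\ge j+n}$. Then $\|\A'\|_S\lsf1$,
so \eqref{hh} gives $\|P_j(\A'\phi_{\ge j+n})\|_S\lsf2^{-\delta n/2}c_j$. By
the chain rule, $[\A(\phi_{<j+n})]_j\ls[\phi_{<j+n}]_j$. Thus
$[\A(\phi)_j]_j$ obeys \eqref{principle} with $f_i=\phi_i$.

By the Leibniz rule, $[B_j]_j\ls[\phi_j]_j+[\A(\phi)_{<j-10}]_j$. The last
term obeys \eqref{principle} with $f_i=\A(\phi)_i$.

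Finally, if $s>j+n$, then \eqref{U} shows that $P_jU_{<s}$ differs from
$P_jU_{<j+n}$ by $\lsf2^{-\delta n/2}c_j$ in $S$. So let $s\le j+n$. Variation
of parameters gives
\[
 \partial_\alpha U_{<s}
 =\int_{-\infty}^sU_{<i}\,(\partial_\alpha B_i)\,U_{<i}^\dagger U_{<s}\,di .
\]
The matrices are orthogonal, so $[U_{<s}]_j\ls\int_{-\infty}^s[B_i]_j\,di$.
This is \eqref{principle} with $f_i=B_i$.
\end{proof}

\subsection{The renormalized wave}
Let $U=U_{<-m}$ and $v=P_{[-5,5]}(U\psi)$.

\begin{lem}\label{l:v}
We have $\|\Box v\|_N\lsf\epsilon^\sigma c_0$ and $\|v\|_S\ls b_0$.
\end{lem}

\begin{proof}
We estimate the integral in \eqref{boxv}. By \eqref{null} and \eqref{U},
\[
 R(s,j)\lsf2^{-\delta|s-j|}c_sc_jc_0 .
\]
Near the diagonal we need more. Let $H$ have unit frequency, and let $i\le-10$
and $n\ge1$. Split $\chi_IH$ at modulation $2^{i-n}$. Use \eqref{fineN} for the
low part, and \eqref{lh} with $X_1^{0,-1/2}\subset N$ for the high part. This
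gives
\[
 \|f_iH\|_N\ls\|f_i\|_S\big(2^{-\delta n}\|H\|_N+2^{(n-i)/2}\|H\|_{L^2}\big).
\]
We apply this to the three null forms in $R(s,j)$. By \eqref{rules} and Lemma
\ref{l:small}, there is a small $\alpha$ such that
\[
 R(s,j)\lsf2^{-\delta n}c_sc_jc_0+2^n(c_j\alpha_s+c_s\alpha_j),\qquad|s-j|\le n .
\]
By Cauchy--Schwarz, $\iint R\lsf n(2^{-\delta n}+2^n\epsilon^\sigma)c_0$.
Taking $2^{-n}\approx\epsilon^{\sigma/2}$ proves the first bound. Since $U$ is
orthogonal and $\|\nabla U\|_{L^\infty}\lsf2^{-m}$, we have
$\|\nabla v(t_0)\|_{L^2}\ls b_0$. The second bound follows from \eqref{lin}.
\end{proof}

\subsection{Removing the gauge}
Multiplying by $U^\dagger$ in the algebra $S$ would cost a power of $F$. We
show that the cost is only logarithmic.

\begin{proof}[Proof of \eqref{goal}]
\step{1}{Reductions}
Let $V=P_{<-10}U^\dagger$ and $V_j=P_jV$. We use the extension of $U$ to
$\R^{2+1}$ from \cite[Proposition 3.1]{ST1}, which is orthogonal and obeys
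\eqref{U} globally. Thus $\|V\|_{L^\infty}\ls1$. By \eqref{U}, \eqref{lh} and
\eqref{hh},
\begin{equation}\label{approx}
 \|v-V^\dagger\psi\|_S+\|\psi-Vv\|_S\lsf2^{-m}c_0,\qquad
 \int2^j\|V_j\|_S\,dj\lsf2^{-m}.
\end{equation}
By \eqref{DS}, the terms $\chi_I\nabla V\,v$ and $\chi_I\nabla V_j\,v$ are
$\lsf2^{-m}c_0$ in $DS$. Put $g=\chi_I\nabla v$, so that $\|g\|_{DS}\ls b_0$.
The Strichartz norms of $Vg$ are $O(b_0)$. By \eqref{lin}, it remains to show
that for each $h$
\[
 |Vg|_h\ls n^2b_0,\qquad n=C\log F,
\]
where $C$ is large and independent of $C_1$.

\step{2}{Frequencies of $V$ below $2^{h-n}$}
The part $T_{<h-20}P_{<h-n}V$ contributes $O(b_0)$, by the second bound in
\eqref{semi}. By \eqref{time},
\[
 \|T_{\ge h-20}P_{<h-n}V\|_{L^2L^\infty}\lsf2^{-n-h/2}.
\]
So this part contributes $O(b_0)$ by the first bound in \eqref{semi}.

\step{3}{Modulations far below the frequency of $V$}
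By \eqref{semi}, what is left is at most
\[
 \int_{j\ge h-n}\ \sum_{l\le h+O(1)}2^{l/2}\|Q_l(V_jg)\|_{L^2}\,dj .
\]
For $l\le j-n$ the summand is $\lsf2^{\delta(l-j)}b_0$. This follows from
\eqref{fineS} for $Q_{<5}g$, and from $\|Q_{\ge5}g\|_{L^2}\ls b_0$ for the
rest. These terms total $\lsf n2^{-\delta n}b_0$, which is at most $b_0$.

\step{4}{Matched modulations}
In the remaining terms $|j-h|+|l-h|\ls n$, so $2^{|j-l|}\lsf1$. Put $f=V_jv$.
By Step 1 we may replace $V_jg$ by $\chi_I\nabla f$. We have
\begin{equation}\label{cut}
 2^{l/2}\|Q_l(\chi_I\nabla f)\|_{L^2}
 \ls\|\nabla f\|_{L^\infty L^2}+2^{-l/2}\|Q_l(\chi_I\Box f)\|_{L^2}.
\end{equation}
To see this, apply $\partial_t\mp i|D_x|$ to $\chi_I(\partial_t\pm i|D_x|)f$.
The result is $-\chi_I\Box f$ plus Dirac masses in time at the endpoints of
$I$. Now divide by $\tau\mp|\xi|$, which has size $\gtrsim2^l$ on the support
of $Q_l$.

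The first term on the right of \eqref{cut} is $O(b_0)$, and its total
contribution is $O(n^2b_0)$. For the second, expand
\[
 \Box f=\Box V_j\,v+V_j\Box v+2\Q(V_j,v).
\]
The function $\Box V_j$ is an average of translates of $\Box U^\dagger$. By
\eqref{boxU}, \eqref{lh} and Lemma \ref{l:v}, the first two terms are
$\lsf\epsilon^\sigma c_0$ in $N\subset X_\infty^{0,-1/2}$. In the third,
\eqref{approx} and \eqref{L2} allow us to replace $v$ by $V^\dagger\psi$. By
the Leibniz rule and \eqref{rules},
\[
 \|\Q(V_j,V^\dagger\psi)\|_{L^2}
 \ls2^{j/2}[P_jU]_j+\|\Q(V_j,V^\dagger)\|_{L^2L^\infty}\,c_0 .
\]
By \eqref{L2}, \eqref{U} and Bernstein's inequality,
\[
 \|\Q(V_j,V^\dagger)\|_{L^2L^\infty}
 \ls\int2^{\max\{i,j\}+\frac12\min\{i,j\}}\|V_i\|_S\|V_j\|_S\,di\lsf2^{j/2-m}.
\]
Since $[P_jU]_j$ is small, the second term in \eqref{cut} contributes
$\lsf\epsilon^\sigma c_0$ in total. This proves \eqref{goal}, and with it
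Proposition \ref{p:control}.
\end{proof}

\section{Sequences with Unbounded $S$ Norm}\label{s:bubble}

Here we prove Proposition \ref{p:bubble}. Constants may now depend on the
bound for the energies, and we pass to subsequences freely.

\step{1}{Many separated concentration points}
By Theorem \ref{t:poly} there are $\eta,F>0$ such that
$ED_J^*[\phi_n]\le\eta$ implies $\|\phi_n\|_{S[J]}\le F$. By continuity and
\eqref{tri}, $I_n$ contains nonoverlapping intervals $J_i$ with
$\|\phi_n\|_{S[J_i]}=2F$, whose number tends to infinity. For each of them
there are $k_i$ and $(t_i,x_i)\in J_i\times\R^2$ such that
\[
 |P_{k_i}\phi_n(t_i,x_i)|>\eta,\qquad|J_i|>\eta r_i,\qquad r_i:=2^{-k_i}.
\]
We have $|\partial_tP_{k_i}\phi_n|\ls r_i^{-1}$. After replacing $\eta$ by
$\eta/2$, we may therefore move $t_i$ to a distance $\gtrsim r_i$ from the
endpoints of $J_i$. Then
\begin{equation}\label{sep}
 r_i+r_j\ls|t_i-t_j|,\qquad i\ne j .
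\end{equation}
Also
$|P_{k_i}\phi_n(t_i,x_i)|\ls\|\nabla\phi_n(t_i)\|_{L^2(B(x_i,Rr_i))}+R^{-1}$.
So for a fixed large $R$, each disc $\{t_i\}\times B(x_i,Rr_i)$ carries energy
$\gtrsim1$.

\step{2}{A lacunary chain}
Call $i,j$ linked if $|x_i-x_j|\le\Lambda|t_i-t_j|$, where $\Lambda$ is a
large constant. By \eqref{sep}, pairwise unlinked discs lie on the graph
$t=\vartheta(x)$ of a single $\frac12$-Lipschitz function
$\vartheta:\R^2\to I_n$. The energy flux through this graph has a nonnegative
density and total mass $E[\phi_n]$. Hence pairwise unlinked families have
bounded size. By Ramsey's theorem there are pairwise linked families whose
size tends to infinity.

Color each triple $t_i<t_j<t_l$ in such a family according to whether
$t_l-t_j\ge t_j-t_i$, and apply Ramsey's theorem again. Reverse time if
necessary, and translate the first point to the origin. We are left with
$\ell_n\to\infty$ points which satisfy
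\[
 t_{i+1}\ge2t_i>0,\qquad|x_i|+r_i\ls t_i .
\]
The annuli $\{\nu t_i\le|x|\le t_i/\nu\}$ have overlap $O(\log(1/\nu))$. If
$\nu=\nu_n\to0$ slowly enough, one of them has energy at most $\nu$ at time
zero. Rescale the corresponding $t_i$ to $1$, and translate time by $2\nu$.

Now $\phi_n$ is defined for $2\nu\le t\le T:=1+2\nu$. Its energy in
$\{\nu\le|x|\le1/\nu\}$ at time $2\nu$ is at most $\nu$. There are bounded
$x_n$ and $r_n$ such that
\begin{equation}\label{conc}
 |P_0f_n(0)|\ge\eta,\qquad f_n(y)=\phi_n(T,x_n+r_ny).
\end{equation}

\step{3}{The weighted energy estimate}
In the cone $r=|x|<t$ put
\[
 u=t-r,\qquad\rho=(t^2-r^2)^{1/2},\qquad w=\rho/u .
\]
Let $L,\underline L=\partial_t\pm\partial_r$, let $\sd$ be the unit angular
derivative, and let
$X=\rho^{-1}(t\partial_t+r\partial_r)=\frac12(wL+w^{-1}\underline L)$.
Contracting the energy-momentum tensor with $\chi(u)X$, as in
\cite[Section 3]{ST2}, gives
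\begin{equation}\label{mor}
 \frac d{dt}\int\chi(u)\mathcal P_0\,dx+\int\chi(u)\rho^{-1}|X\phi|^2dx
 =\int\chi'(u)\mathcal P_L\,dx,
\end{equation}
where
\begin{align*}
 4\mathcal P_0&=w|L\phi|^2+(w+w^{-1})|\sd\phi|^2+w^{-1}|\underline L\phi|^2,\\
 2\mathcal P_L&=w|L\phi|^2+w^{-1}|\sd\phi|^2 .
\end{align*}
Apply the usual energy identity in the domain of dependence of the annulus.
It shows that the flux of $\phi_n$ through $\{u=\nu\}$ is $O(\nu)$, and that
so is the energy in $\{T-\nu\le|x|\le1/\nu-1\}$ at time $T$. Now take
$\chi=1_{u\ge\nu}$ in \eqref{mor}. We have $w\approx1$ on the initial disc,
and $w\ls\nu^{-1/2}$ on the lateral boundary. Hence
\begin{equation}\label{mor2}
 \sup_t\int_{u\ge\nu}\mathcal P_0\,dx
 +\iint_{u\ge\nu}\rho^{-1}|X\phi_n|^2\,dx\,dt\ls1 .
\end{equation}

\step{4}{Time-like energy at time $T$}
We claim that for some $\gamma>0$, along a subsequence, the energy of
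$\phi_n(T)$ in $\{|x|\le1-\gamma\}$ is at least $\gamma$.

If not, $\nabla\phi_n(T)\to0$ in $L^2_{loc}$ off the unit circle. By
\eqref{mor2}, the integral of $|\sd\phi_n(T)|^2$ over
$\{1-\gamma\le|x|\le T-\nu\}$ is $O((\gamma+\nu)^{1/2})$ for every $\gamma$.
So $\sd\phi_n(T)\to0$ in $L^2_{loc}(\R^2)$. Let $x_n\to x_*$ and $r_n\to r_*$,
and let $f$ be a weak limit of $f_n$. If $r_*>0$ or $|x_*|\ne1$, then
$\nabla_xf=0$ almost everywhere. Otherwise $x_*^\perp\cdot\nabla_xf=0$, which
again forces $\nabla_xf=0$ because $\nabla_xf\in L^2$. This contradicts
\eqref{conc}.

\step{5}{Time-like energy at earlier times}
Let $\nu^{1/2}\le t_*\le1$. The formula for $X$ gives
\[
 u^{-1}\mathcal P_L\ls\rho^{-1}|X\phi_n|^2+u^{1/2}t^{-3/2}|\underline L\phi_n|^2
 +(ut)^{-1/2}|\sd\phi_n|^2 .
\]
Integrate over $\{t_*\le t\le T,\ \nu\le u\le t_*\}$. The first term is $O(1)$
by \eqref{mor2}, and the second by conservation of energy. The third is $O(1)$
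because the flux through each cone $u=\mathrm{const}$ is bounded.

For $0<\beta<\gamma$, take $\chi$ increasing from $0$ to $1$ on
$[\beta^2t_*,\beta t_*]$, with $\chi'(u)=(u\log(1/\beta))^{-1}$ there. For
large $n$, \eqref{mor} gives
\[
 \int_{t=t_*}\chi\mathcal P_0\,dx\ge\int_{t=T}\chi\mathcal P_0\,dx
 -\frac C{\log(1/\beta)} .
\]
By Step 4, the right side is $\gtrsim1$ once $\beta$ is fixed small enough.
Thus
\begin{equation}\label{timelike}
 \int_{|x|\le(1-\beta^2)t}|\nabla\phi_n(t)|^2dx\gtrsim1,\qquad\nu^{1/2}\le t\le1 .
\end{equation}

\step{6}{Extraction of the soliton}
By \eqref{mor2}, there are intervals $[s_n/2,4s_n]\subset[\nu^{1/2},1]$ over
which the space-time integral tends to zero. Rescale $s_n$ to $1$. Then
\eqref{timelike} holds on $[\frac12,4]$, and
\[
 g_n(t)=\int_{u\ge\nu/s_n}|X\phi_n(t)|^2dx
\]
tends to zero in $L^1[\frac12,4]$. By the weak type maximal inequality, there
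are $t_n\to t_\infty$ in $[1,2]$ such that
\begin{equation}\label{max}
 \sup_{0<r<1/2}\ r^{-1}\int_{|t-t_n|<r}g_n(t)\,dt\longrightarrow0 .
\end{equation}
Let $\mu$ be a weak limit of the measures $|\nabla\phi_n(t_n)|^2dx$, and put
$E_1=E_0/2$.

Suppose that $\mu$ has no atom of mass greater than $E_1$ in
$\{|x|<t_\infty\}$. By finite speed of propagation, Proposition
\ref{p:comp}(1) applies near every point of the disc
$\{t_\infty\}\times\{|x|<t_\infty\}$. So $\phi_n$ converges in $H^1_{loc}$ on
a neighborhood of this disc to a finite energy wave map which depends only on
$x/t$. It is a weakly harmonic map on the hyperbolic plane, hence smooth
\cite{H}. By Proposition \ref{p:comp}(2) it is constant. This contradicts
\eqref{timelike}.

Hence $\mu(\{z_\infty\})>E_1$ for some $|z_\infty|<t_\infty$. Choose a small
closed ball $B$ about $z_\infty$ with $\mu(2B\setminus\{z_\infty\})<E_1$. Let
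$\lambda_n$ be the least radius for which some ball $B(z_n,\lambda_n)$, with
$z_n\in B$, has energy $E_1$ at time $t_n$. Then $\lambda_n\to0$ and
$z_n\to z_\infty$. Put
\[
 \Phi_n(t,x)=\phi_n(t_n+\lambda_nt,\ z_n+\lambda_nx),\qquad
 X_\infty=X(t_\infty,z_\infty).
\]
For large $n$, every unit ball in a given compact set has energy at most $E_1$
at time zero. By \eqref{max}, $X_\infty\Phi_n\to0$ in $L^2_{loc}$. Proposition
\ref{p:comp}(1) gives $\Phi_n\to\Phi$ in $H^1_{loc}((-c,c)\times\R^2)$, where
$\Phi$ is a finite energy wave map with $X_\infty\Phi=0$.

The vector $X_\infty$ is constant and time-like, so $\Phi$ is a Lorentz
transform of a finite energy harmonic map. It is not constant, because
$\Phi_n$ has energy at least $E_1$ in $B(0,2)$ for all $|t|\le1$. Thus $\Phi$
is a soliton, and Proposition \ref{p:bubble} is proved. \qed

\begin{thebibliography}{99}
\bibitem{B} J. Bourgain, \emph{Global wellposedness of defocusing critical
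nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. 12 (1999).
\bibitem{CKL} E. Chiodaroli, J. Krieger, J. L\"uhrmann, \emph{Concentration
compactness for critical radial wave maps}, arXiv:1611.08557.
\bibitem{G} R. Grinis, \emph{Quantization of time-like energy for wave maps
into spheres}, arXiv:1601.07452.
\bibitem{H} F. H\'elein, \emph{R\'egularit\'e des applications faiblement
harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad.
Sci. Paris 312 (1991).
\bibitem{IT} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic
defocusing dispersive equations: Part I}, arXiv:2205.12212.
\bibitem{KRT} S. Klainerman, I. Rodnianski, T. Tao, \emph{A physical space
approach to wave equation bilinear estimates}, arXiv:math/0106091.
\bibitem{KS} J. Krieger, W. Schlag, \emph{Concentration compactness for
critical wave maps}, arXiv:0908.2474.
\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and
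applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{SU} J. Sacks, K. Uhlenbeck, \emph{The existence of minimal immersions
of 2-spheres}, Ann. of Math. 113 (1981).
\bibitem{Sm} P. Smith, \emph{Conditional global regularity of Schr\"odinger
maps: subthreshold dispersed energy}, Anal. PDE 6 (2013).
\bibitem{ST1} J. Sterbenz, D. Tataru, \emph{Energy dispersed large data wave
maps in $2+1$ dimensions}, Comm. Math. Phys. 298 (2010). Numbering as in
arXiv:0906.3384.
\bibitem{ST2} J. Sterbenz, D. Tataru, \emph{Regularity of wave-maps in
dimension $2+1$}, Comm. Math. Phys. 298 (2010), arXiv:0907.3148.
\bibitem{T1} T. Tao, \emph{Global regularity of wave maps II. Small energy in
two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{T2} T. Tao, \emph{Spacetime bounds for the energy-critical nonlinear
wave equation in three spatial dimensions}, Dyn. Partial Differ. Equ. 3 (2006).
\bibitem{T3} T. Tao, \emph{An inverse theorem for the bilinear $L^2$
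Strichartz estimate for the wave equation}, arXiv:0904.2880.
\bibitem{T4} T. Tao, \emph{Global regularity of wave maps III--VII}; see
arXiv:0805.4666, 0906.2833, 0908.0776.
\bibitem{Tat} D. Tataru, \emph{Rough solutions for the wave maps equation},
Amer. J. Math. 127 (2005).
\bibitem{WZ} S. Wang, Y. Zhou, \emph{Physical space approach to wave equation
bilinear estimates revisit}, arXiv:2303.13081.
\end{thebibliography}

\end{document}
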